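\documentclass[11pt,fleqn]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\E}{\mathbb{E}}
\newcommand{\veps}{\varepsilon}
\newcommand{\etal}{{\it et al.\ }}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\title{Approximate nearest neighbor search for $\ell_p$-spaces $(2<p<\infty)$\\ via weighted decision trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give an $O(\log p)$-approximate nearest neighbor structure for $n$ points in $\ell_p^d$, $2<p<\infty$,
with size $O(d^2n^{1+\veps})$ and query time polynomial in $d\log n$.
This proves a conjecture stated by Krauthgamer and Petruschka, whose approximation factor
$p^{O(1)+\log\log p}$ was the best known in polynomial space.
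We also give structures for every approximation factor $c>1$, together with lower bounds for
randomized decision trees. For each fixed $c>3$ other than an odd integer, the upper and lower bounds on the
space exponent agree up to a constant factor.
\end{abstract}

\section{Introduction}

In nearest neighbor search we store a database $V$ of $n$ vectors in $\mathbb{R}^d$, so that the vector of $V$
closest to a later query $q$ can be found quickly. In high dimension one settles for a
{\em $c$-approximate nearest neighbor} ($c$-ANN), which is a point of $V$ at most $c$ times farther from $q$ than the
closest one. We measure distances in the $\ell_p$-norm and ask for query time polynomial in $d\log n$.
The question is how much space is then needed for a given $c$.

Good answers have long been available at both ends of the range of $p$. In Euclidean space, a $(1+\veps)$-ANN can be found
with space roughly $n^{O(1/\veps^2)}$ \cite{IM98,KOR00,HIM12}. In $\ell_\infty$, Indyk \cite{In01} obtained an
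$O(\log_\rho\log d)$-ANN with space roughly $n^\rho$. Both tradeoffs are matched by lower bounds in restricted
models \cite{AIP06,ACP08}.

For $2<p<\infty$ progress has been slower. Bartal and Gottlieb \cite{BG19} used the Mazur map to obtain a
$2^{O(p)}$-ANN in polynomial space. They also used an embedding into $\ell_\infty$ to obtain an
$O(\log\log d\,\log^{1/p}n)$-ANN (see also \cite{An09}). Krauthgamer, Petruschka and Sapir \cite{KPS25} applied the
Mazur map recursively and reached approximation $p^{O(1)}$, but with space $n^{O(\log p)}$.
The best bound in polynomial space is $p^{O(1)+\log\log p}$, due to Krauthgamer and Petruschka \cite{KP26}.
They conjectured that $O(\log p)$ is achievable, which would interpolate between the results for $\ell_2$ and for
$\ell_\infty$.

\paragraph{Our contribution.}
Our first result proves this conjecture, and with almost linear space. Fix $\veps>0$. For every $\rho\ge 1+\veps$ we give a
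structure of size $O(d^2n^\rho)$ that returns an $O(1+\log_\rho p)$-ANN in time $O(d^2\log^3n)$
(Theorem \ref{thm:main}).

We then fix the approximation factor $c$ and ask for the best space exponent, that is, the least $\rho$ for which size
$O(d^2n^\rho)$ suffices. With query time $O(\rho\, d^2\log^3 n)$ we obtain the following, where $j\ge1$ is an integer:
\begin{itemize}
\item When $4j-1<c<4j+1$, exponent $O(p^{1/j})$ (Theorem \ref{thm:steps}).
\item When $4j+1<c<4j+3$, exponent $O((p/\log p)^{1/j})$ (Theorem \ref{thm:steps}).
\item When $1<c\le3$, exponent $p^{O(1)}\big(\frac{2}{c-1}\big)^p\log\frac{8}{c-1}$ (Theorem \ref{thm:small}).
\end{itemize}
In particular, for every fixed $p$ a $(1+\veps)$-ANN can be found with fast queries and polynomial space
$d^2n^{O(\veps^{-p}\log(1/\veps))}$. We know of no earlier result of this kind for any $p>2$.

Finally, we show that these bounds are essentially the best possible for randomized decision trees with arbitrary tests,
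a model that contains our near neighbor structures (Theorem \ref{thm:lower}). In this model polynomial size forces
$c=\Omega(\log p)$. The first two exponents above are optimal up to a factor depending only on $c$, and the third is
optimal up to the factor $p^{O(1)}\log\frac8{c-1}$. So the optimal exponent is exponential in $p$ for $c<3$ and polynomial
in $p$ for $c\ge3$. We do not prove these lower bounds for unrestricted data structures.

The main construction (Section \ref{sec:tree}) is a decision tree in the style of Indyk's. Its tests are random, and they
sometimes point away from the nearest neighbor. For this reason a point that fails a test is not discarded, and only loses weight.
A single root-to-leaf search can then absorb the errors. The search ends at a point of $\mathbb{R}^d$ close to the query.
For $c\le 3$ we follow it with a lookup in a table indexed by a short sketch of the query (Section \ref{sec:sketch}).

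\subsection{Related work}

Better approximations were known when the query time may be a small power of $n$. In that regime Andoni \etal \cite{ANNRW18}
and Kush, Nikolov and Tang \cite{KNT21} obtained approximation $O(p)$, and Andoni and Shekel Nosatzki \cite{AN25} obtained
$O(\log p)$. Bao \etal \cite{BBM25} obtained any approximation $c$ above an absolute constant, with query time about $n^\veps d$ and
space $d\,n^{O(p/c)\log(1/\veps)}$. For such $c$, Theorem \ref{thm:main} replaces the exponent $O(p/c)$ by $p^{O(1/c)}$ and
removes the factor $n^\veps$ from the query time.

Several of our ingredients come from earlier work. The choice of thresholds in Section \ref{sec:tree} is a weighted form of
Indyk's separator argument \cite{In01}. Scaling coordinates by heavy-tailed variables is the method of \cite{An09,BG19}.
Bao \etal \cite{BBM25} combine such scaling with centering at the coordinate-wise median, comparison of norms and hashing of
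coordinate indices, all of which we also use. Penalizing candidates instead of discarding them is classical in searching with
lies \cite{RMKWS80} and in online learning \cite{LW94}. Tables indexed by sketches go back to \cite{KOR00}, and our
sketch is related to the sampling protocols of Andoni, B{\l}asiok and Filtser \cite{ABF23} for inner products in $\ell_p$.

Our lower bounds use the rectangle method of \cite{MNSW98} and a form of the robust expansion of \cite{PTW10}.
The hard distribution for $c>3$ is modeled on that of Andoni, Croitoru and P\u{a}tra\c{s}cu \cite{ACP08} for $\ell_\infty$;
see also \cite{KP12}. Those works already point to $\log p$ as the barrier for polynomial space. Our addition is
the value of the exponent for a given $c$.

\subsection{Preliminaries}

Throughout, $2<p<\infty$, $n\ge2$, and $\|\cdot\|$ is the $\ell_p$-norm. Size is counted in words. Arithmetic on reals, including
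$p$-th powers, takes unit time. Success probabilities refer to a fixed query and are taken over the preprocessing.

\paragraph{Fr\'echet variables.}
A Fr\'echet variable $Z$ has $\Pr[Z\le z]=\exp(-z^{-p})$ for $z>0$, and so $\Pr[Z>z]\le z^{-p}$.
If the $Z_i$ are independent Fr\'echet variables, then the $(|v_i|Z_i)^{-p}$ are independent exponential variables with
rates $|v_i|^p$. This gives the following.

\begin{fact}\label{fact:frechet}
For $v\neq0$, the variable $\max_i|v_i|Z_i$ is distributed as $\|v\|Z$. The maximum is attained at $i$ with probability
$|v_i|^p/\|v\|^p$.
\end{fact}

\paragraph{Concentration.}
We use the Chernoff and Hoeffding bounds, and Bernstein's inequality in the following form. If $|Y|\le M$, then the average of $N$
independent copies of $Y$ differs from $\E Y$ by more than $a$ with probability at most
$2\exp\big(-Na^2/(2\E Y^2+2Ma)\big)$.

\section{Background: The near neighbor problem}\label{sec:background}

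In the {\em $c$-approximate near neighbor problem} a radius is fixed in advance, and by scaling we take it to be $1$.
If some $x^*\in V$ has $\|q-x^*\|\le1$, the structure must return a point of $V$ within distance $c$ of $q$.
We always check the distance of the returned point, so an incorrect point is never reported.
The following reduction is due to Har-Peled, Indyk and Motwani \cite{HIM12}.

\begin{lemma}\label{lem:him}
Suppose the $c$-approximate near neighbor problem can be solved with probability $\frac23$ in size $S(n)$ and query time $T(n)$,
where $S(n)/n$ and $T(n)$ are non-decreasing. Then for every $0<\zeta\le1$ there is a $(1+\zeta)c$-ANN structure with size
$O(\zeta^{-1}S(n)\log^3n)$ and query time $O(T(n)\log^2n+d/\zeta)$, which is correct with probability $1-n^{-2}$.
\end{lemma}

The reduction itself makes $O(\log n)$ near neighbor queries and multiplies the size by $O(\zeta^{-1}\log^2n)$.
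The extra logarithm pays for independent repetitions. The term $d/\zeta$ covers the case $n=O(1/\zeta)$, in which we scan $V$.

Indyk's structure for $\ell_\infty$ asks questions of the form ``is $q_i>s+1$?''. A positive answer rules out the points with
$x_i\le s$, and a negative answer rules out those with $x_i>s+2$. Points in between are passed to both children, and $s$ is
chosen so that few points are duplicated. We will replace the coordinate $x_i$ by a random function $\pi(x)$, for which
$|\pi(q)-\pi(x^*)|\le1$ holds only most of the time.

\section{ANN for $\ell_p$-space via weighted decision trees}\label{sec:tree}

In this section we build a tree that leads every query with a near neighbor to a stored point of $\mathbb{R}^d$, called a center,
at a small distance $r$ from it. Section \ref{sec:tests} constructs the test made at one node. Section \ref{sec:search} assembles the tree
and proves the main theorem, and Section \ref{sec:steps} treats constant approximation factors.

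\paragraph{Parameters.}
The construction depends on an integer $j\ge1$ and on reals $\gamma,\delta\in(0,1]$, $\rho\ge1$, $\theta$ and $t$. Put
\begin{equation}\label{eq:par}
\beta=\frac{\theta}{8\min\{d,(16t/\gamma)^p\}},\qquad
\kappa=\frac{\delta\theta\beta}{200},\qquad
L=\ln\frac1\kappa,\qquad
\Lambda=\frac{1000L}{\delta\theta},\qquad
r=t\Lambda^{1/p}.
\end{equation}
Note that $\beta\le\frac1{16}$ and $\kappa\le\theta/12$ whenever $\theta\le\frac12$, and that
\begin{equation}\label{eq:L}
L\le p\ln\frac{16t}{\gamma}+\ln\frac{1600}{\delta\theta^2}.
\end{equation}
We require one of the following two settings:
\begin{itemize}
\item[(I)] $\theta=\frac12$, \ $t=2j-1+\gamma$, \ and \ $\rho^j\ge8L$.
\item[(II)] $2^{-p}\le\theta\le\frac14$, \ $t=2j+\gamma$, \ $(1-\theta/4)^\rho\le\theta$, \ and \ $\rho^j\ln\frac1{2\theta}\ge L$.
\end{itemize}
Setting (II) is needed only for the second part of Theorem \ref{thm:steps}, and may be ignored on a first reading.

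\subsection{Random tests}\label{sec:tests}

\paragraph{The center.}
Let $\mu$ be a probability distribution on $V$. For each coordinate $i$, let $m_i-b_i\le m_i+b_i$ be a $\theta$-quantile and a
$(1-\theta)$-quantile of $x_i$ under $\mu$, chosen among the values that $x_i$ takes. So for both signs $\sigma=\pm1$,
\begin{equation}\label{eq:quant}
\mu\{\sigma(x_i-m_i)>b_i\}\;\le\;\theta\;\le\;\mu\{\sigma(x_i-m_i)\ge b_i\}.
\end{equation}
In setting (I) we take $m_i$ to be a median and $b_i=0$. The vector $m$ is the {\em center} of $\mu$.

Let $R\ge0$ be the least radius with $\mu\{\|x-m\|>R\}\le\theta/3$. Then $\mu\{\|x-m\|<R\}\le1-\theta/3$.
Call $x$ an {\em inner} point if $\|x-m\|\le R$, and put
\[ D=\max\{r,\;R-2j-1\}. \]
Since $D\ge t\ge2j-1$, we have $R\le4D$. For each $i$, the inner points with $|x_i-m_i|\ge b_i$ have mass at least $2\theta/3$.
Summing over $i$ gives $\frac{2\theta}3\|b\|^p\le R^p$, and so $\|b\|\le3R$ because $\theta\ge2^{-p}$.
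Hence every inner point $x$ satisfies
\begin{equation}\label{eq:inner}
\sum_i\big(|x_i-m_i|+b_i\big)^p\le(4R)^p\le(16D)^p .
\end{equation}

\paragraph{The test function.}
Draw independent uniform signs $\sigma_1,\dots,\sigma_d$ and independent variables $Z_1,\dots,Z_d\ge0$ with
\[ \Pr[Z_i>z]=\beta\min\{1,z^{-p}\}\qquad(z>0). \]
Thus $Z_i=0$ with probability $1-\beta$. A fair coin then selects $\pi$ to be either the {\em radial} function
$\pi(x)=R-\|x-m\|$, or the {\em coordinate} function
\[ \pi(x)=\max_i\pi_i(x),\qquad \pi_i(x)=\frac tD\,Z_i\big(\sigma_i(x_i-m_i)+b_i\big). \]

\begin{lemma}\label{lem:test}
The random function $\pi$ satisfies
\begin{itemize}
\item Error: If $\|q-x\|\le1$, then $\Pr[\,|\pi(q)-\pi(x)|>1\,]\le\beta/(2\Lambda)$.
\item Separation: If $\|q-m\|>r$, then with probability at least $\beta/8$ one of the following holds.
\begin{itemize}
\item[(a)] $\pi(q)>2j+1$ and $\mu\{\pi>0\}\le1-\theta/3$.
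\item[(b)] For some $u\ge0$, which is $0$ in setting (I), we have $\pi(q)>t+u$ and
\[ \mu\{\pi>\gamma\}\le1-\tfrac\theta3,\qquad \mu\{\pi>\max(\gamma,2u)\}\le\tfrac{5\theta}3,\qquad \mu\{\pi\ge2u\}\ge\theta. \]
\end{itemize}
\end{itemize}
\end{lemma}

\begin{proof}
The radial function is $1$-Lipschitz, so it never errs. The coordinate function errs only if $\frac tDZ_i|q_i-x_i|>1$ for some $i$.
This has probability at most $\sum_i\beta(t|q_i-x_i|/D)^p\le\beta(t/r)^p=\beta/\Lambda$, which proves the first claim.

Now let $\|q-m\|>r$. If $\|q-m\|<D$, then $D=R-2j-1$ and the radial function satisfies (a). So assume $\|q-m\|\ge D$.
We show that the coordinate function satisfies (b) with probability at least $\beta/4$.

Let $E_i$ be the event that $Z_i\sigma_i(q_i-m_i)>D$. Then $\Pr[E_i]=\frac\beta2\min\{1,|q_i-m_i|^p/D^p\}$.
These probabilities are each at most $\beta/2$, and they sum to at least $\beta/2$. So there is a set $I$ of coordinates with
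$\beta/2\le\sum_{i\in I}\Pr[E_i]\le\beta$.

Say that coordinate $l$ {\em disturbs} the point $x$ if $\frac tDZ_l(|x_l-m_l|+b_l)>\gamma$. By \eqref{eq:inner}, a fixed inner point is
disturbed by some coordinate with probability at most $\beta\min\{d,(16t/\gamma)^p\}=\theta/8$.
For $i\in I$, let $G_i$ be the event that the inner points disturbed by coordinates other than $i$ have mass at most $\theta/3$, and that
no $E_l$ with $l\in I\setminus\{i\}$ occurs. By Markov's inequality, $\Pr[G_i]\ge1-\frac38-\beta\ge\frac12$.
The event $G_i$ is independent of $E_i$, and the events $E_i\cap G_i$ are disjoint. Hence one of them occurs with probability at least $\beta/4$.

Suppose that $E_i\cap G_i$ occurs, and put $u=\frac tDZ_ib_i$. Then $\pi(q)\ge\pi_i(q)>t+u$. Since $Z_i>0$, \eqref{eq:quant} gives
\[ \mu\{\pi_i>0\}\le1-\theta,\qquad \mu\{\pi_i>2u\}\le\theta\le\mu\{\pi_i\ge2u\}. \]
Outside a set of mass $2\theta/3$, a point is inner and is disturbed by no coordinate other than $i$, so it has
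$\pi\le\max(\pi_i,\gamma)$. Also $\pi\ge\pi_i$ everywhere. The three inequalities of (b) follow.
\end{proof}

\paragraph{The threshold.}
Given $\pi$, define the non-increasing step function
\[ F(s)=\kappa+(1-\kappa)\,\mu\{\pi>s\}. \]
Call a real number $s$ {\em admissible} if
\[ F(s)\le1-\theta/4\qquad\text{and}\qquad F(s)^\rho\le F(s+2). \]
All large $s$ are admissible, the admissible numbers are bounded below, and $F$ is right-continuous.
So there is a least admissible number, which we call the {\em threshold} of $\pi$. It equals $\pi(x)$ or $\pi(x)-2$ for some $x\in V$,
and can be found by sorting.

\begin{lemma}\label{lem:threshold}
Let $s$ be the threshold of $\pi$. If $\|q-m\|>r$, then $\pi(q)>s+1$ with probability at least $\beta/8$.
\end{lemma}

\begin{proof}
We first observe that for any real $s_0$ and integer $k\ge1$,
\begin{equation}\label{eq:ladder}
F(s_0)\le1-\theta/4\ \text{ and }\ F(s_0)^{\rho^k}\le\kappa\qquad\Longrightarrow\qquad s+1\le s_0+2k-1 .
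\end{equation}
Indeed, if none of $s_0,s_0+2,\dots,s_0+2k-2$ were admissible, then each would violate the second condition of admissibility.
This would give $F(s_0+2k)<F(s_0)^{\rho^k}\le\kappa$, which is impossible.

It suffices to show that each of (a) and (b) in Lemma \ref{lem:test} implies $\pi(q)>s+1$.
Since $\kappa\le\theta/12$, case (a) gives $F(0)\le1-\theta/4$. Case (b) gives $F(\gamma)\le1-\theta/4$ and $F(\max(\gamma,2u))\le2\theta$.

In setting (I) we have $(1-\theta/4)^{\rho^j}=(7/8)^{\rho^j}\le\exp(-\rho^j/8)\le\kappa$.
Apply \eqref{eq:ladder} with $k=j$. In case (a), $s_0=0$ gives $s+1\le2j-1<\pi(q)$. In case (b), $s_0=\gamma$ gives $s+1\le t<\pi(q)$.

In setting (II) there are three possibilities.
\begin{itemize}
\item Case (a) holds. Then $F(0)^{\rho^{j+1}}\le\theta^{\rho^j}\le\kappa$, so \eqref{eq:ladder} gives $s+1\le2j+1<\pi(q)$.
\item Case (b) holds with $2u>2+\gamma$. Then $F(\gamma+2)\ge\mu\{\pi\ge2u\}\ge\theta\ge F(\gamma)^\rho$.
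So $\gamma$ is admissible, and $s+1\le\gamma+1<\pi(q)$.
\item Case (b) holds with $2u\le2+\gamma$. Take $s_0=\max(\gamma,2u)$, so that $s_0\le1+\gamma+u$. Here $F(s_0)\le2\theta\le1-\theta/4$ and
$(2\theta)^{\rho^j}\le\kappa$. So \eqref{eq:ladder} gives $s+1\le s_0+2j-1\le t+u<\pi(q)$. \qedhere
\end{itemize}
\end{proof}

\subsection{Nearest neighbor search with logarithmic approximation}\label{sec:search}

\paragraph{The tree.}
Let
\[ H=\Big\lceil\frac{192\ln n}{\theta\beta}\Big\rceil\le\frac{200\ln n}{\theta\beta}. \]
For each depth $h<H$ we independently draw one coin, one vector of signs and one vector $(Z_i)$. These are shared by all nodes of that depth.

During preprocessing, each node assigns a weight $w(x)$ to every $x\in V$. At the root all weights are $1$. Consider a node of depth less than $H$ with
total weight $W$. We apply Section \ref{sec:tests} to $\mu=w/W$, and store $m$, $b$, $R$ and the threshold $s$. The node has two children:
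\begin{itemize}
\item In the right child, the weight of each point with $\pi(x)\le s$ is multiplied by $\kappa$. Its total weight is $F(s)\,W$.
\item In the left child, the weight of each point with $\pi(x)>s+2$ is multiplied by $\kappa$. Its total weight is $(1+\kappa-F(s+2))\,W$.
\end{itemize}
A child is {\em pruned}, that is not built, if its total weight is below $n^{-\delta}$. The weights themselves are not stored.

A query $q$ starts at the root. At each node it stops successfully if $\|q-m\|\le r$. Otherwise it moves right if $\pi(q)>s+1$, and left if not.
It fails if it moves to a pruned child or reaches depth $H$.

\begin{lemma}\label{lem:tree}
The tree has at most $(H+1)\,n^{(1+2\delta)\rho}$ nodes. If some $x^*\in V$ has $\|q-x^*\|\le1$, then with probability at least $\frac56$ the
search stops at a node whose center satisfies $\|q-m\|\le r$. The search takes time $O(dH)$.
\end{lemma}

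\begin{proof}
The threshold is admissible and $0\le1+\kappa-F(s+2)\le1$. Hence
\[ F(s)^\rho+\big(1+\kappa-F(s+2)\big)^\rho\le F(s+2)+1+\kappa-F(s+2)=1+\kappa . \]
So the sum of $W^\rho$ over the nodes of any one depth is at most $n^\rho(1+\kappa)^H\le n^{\rho+\delta}$.
Every node has $W^\rho\ge n^{-\delta\rho}$, and the bound on the number of nodes follows. The time per node is $O(d)$.

For correctness, run the search in the tree without pruning. Let $W_h$ be the total weight of the node visited at depth $h$, with $W_h=0$ if the
search has stopped earlier. Condition on the random choices for the depths below $h$. These determine the node at depth $h$ and its distribution $\mu$.
If the search does not stop there, then by Lemma \ref{lem:threshold} it moves right with probability at least $\beta/8$. A move to the right multiplies the
total weight by at most $1-\theta/4$, and no move increases it. Therefore
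\[ \E W_H\le n\,(1-\theta\beta/32)^H\le n^{-5},\qquad\text{and so}\qquad\Pr[W_H\ge n^{-\delta}]\le n^{-4}\le\tfrac1{16}. \]

The weight of $x^*$ drops in a step of the search only if $|\pi(q)-\pi(x^*)|>1$. By Lemma \ref{lem:test}, the expected number of such steps is at most
$H\beta/(2\Lambda)\le\delta\ln n/(10L)$. So with probability at least $\frac9{10}$ there are at most $\delta\ln n/L$ of them, and then the weight of $x^*$
stays at least $\kappa^{\delta\ln n/L}=n^{-\delta}$.

With probability at least $1-\frac1{16}-\frac1{10}>\frac56$, the weight of $x^*$ stays at least $n^{-\delta}$ and also $W_H<n^{-\delta}$.
The first property shows that no visited node is pruned. The two together show that the search stops before depth $H$.
\end{proof}

The tree solves the near neighbor problem once each center is paired with a database point.

\begin{corollary}\label{cor:near}
In either setting, the $(2r+1)$-approximate near neighbor problem can be solved with probability $\frac56$, in size
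$O(\theta^{-2}d^2\,n^{(1+2\delta)\rho}\log n)$ and query time $O(\theta^{-2}d\min\{d,(16t/\gamma)^p\}\log n)$.
\end{corollary}

\begin{proof}
Store at each node the point $z\in V$ nearest to its center $m$, and return $z$ if the search stops there.
Then $\|z-m\|\le\|x^*-m\|\le r+1$, so $\|q-z\|\le2r+1$. Each node and each depth needs $O(d)$ words.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
Fix $0<\veps\le1$. For every $p>2$, $\rho\ge1+\veps$ and $V\subset\ell_p^d$, there is a data structure of size $O(d^2n^\rho)$ that returns an
$O(1+\log_\rho p)$-ANN in time $O(d^2\log^3n)$, and is correct with probability $1-n^{-2}$. The implied constants depend only on $\veps$.
In particular, size $O(d^2n^{1+\veps})$ suffices for an $O(\log p)$-ANN.
\end{theorem}

\begin{proof}
We use setting (I) with $\sqrt\rho$ in place of $\rho$. Let $\gamma=1$, let $1+3\delta=\sqrt{1+\veps}$, and let $j=\lceil C\log_\rho p\rceil$ for a
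constant $C\ge1$ to be chosen. Then $t=2j\le2+2C\ln p/\ln(1+\veps)$. By \eqref{eq:L}, $8L\le Ap^2\ln(C+1)$ for some $A$ that depends only on $\veps$.
Choose $C$ so that $A\ln(C+1)\le2^{C/2-2}$ and $C\ge4$. Then
\[ 8L\le p^{C/2}\le(\sqrt\rho\,)^j, \]
as setting (I) requires. Moreover $\Lambda=O(p^2)$, so $\Lambda^{1/p}=O(1)$ and $2r+1=O(j)$.

Now apply Corollary \ref{cor:near}, and then Lemma \ref{lem:him} with $\zeta=1$. The size is $O(d^2n^{(1+2\delta)\sqrt\rho}\log^4n)$.
This is $O(d^2n^\rho)$ because $\log^4n=O(n^\delta)$ and $1+3\delta\le\sqrt\rho$.
\end{proof}

Each node is built in time $O(dn\log n)$, so the preprocessing time is polynomial for fixed $\rho$. For fixed $p$, Corollary \ref{cor:near} shows that
the query time is $O(d\log^3n)$. When $p>\log_2d$ we may replace $p$ by $\log_2d$ at the cost of a factor $2$ in the approximation.
So the approximation is also $O(\log\log d)$ for every $p$, as in Indyk's theorem.

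\subsection{Constant approximation}\label{sec:steps}

The factor $\Lambda^{1/p}$ tends to $1$ as $p$ grows. This lets us track the approximation factor precisely.

\begin{theorem}\label{thm:steps}
Fix an integer $j\ge1$ and a real $c>4j-1$. For every $p>2$ and $V\subset\ell_p^d$, there is a data structure of size $O(d^2n^\rho)$ that returns a
$c$-ANN in time $O(\rho\,d^2\log^3n)$ with probability $1-n^{-2}$, where
\begin{itemize}
\item $\rho=O(p^{1/j})$, and
\item $\rho=O((p/\log p)^{1/j})$ if $c>4j+1$.
\end{itemize}
The implied constants depend only on $c$.
\end{theorem}

\begin{proof}
We may assume that $p$ exceeds a constant depending on $c$. Smaller $p$ are covered by Theorem \ref{thm:small} with approximation factor $3$,
and that theorem relies only on Lemmas \ref{lem:him}, \ref{lem:tree} and \ref{lem:sketch}.
Take $\delta=1$, and fix $\gamma$ so small that $2t+1<c$. We use setting (I) for the first bound and setting (II) for the second.

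In setting (I), \eqref{eq:L} gives $L=O(p)$, and we take $\rho=(8L)^{1/j}$.

In setting (II), let $A=1+\ln(16t/\gamma)$, $\rho=(3jAp/\ln p)^{1/j}$ and $\theta=\rho^{-1/2}$. For large $p$ we have $2^{-p}\le\theta\le\frac14$ and
$(1-\theta/4)^\rho\le\exp(-\sqrt\rho/4)\le\theta$. Also for large $p$, we have $L\le Ap$ and $\ln\frac1{2\theta}\ge\frac{\ln p}{3j}$, so that
$\rho^j\ln\frac1{2\theta}\ge L$. All requirements of the setting hold.

In both settings $\Lambda=O(p^2)$, so $2r+1\to2t+1<c$ as $p\to\infty$, uniformly in $d$. Also $\theta^{-2}=O(\rho)$.
The theorem follows from Corollary \ref{cor:near} and Lemma \ref{lem:him} with a small constant $\zeta$, after multiplying $\rho$ by a constant.
\end{proof}

\section{ANN for $\ell_p$-space via sketching the query}\label{sec:sketch}

In this section we treat $1<c\le3$. The tree supplies a center, which we move to the origin, such that $\|q\|^p=O(p\log p)$.
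We then describe $q$ by a sample of its coordinates. Such a sample misses coordinates in which $q$ is small and a database point is large.
So we first replace the distance by a quantity to which these coordinates contribute a known amount.

\subsection{A surrogate for the distance}

Fix $0<\tau\le1$. For reals $a,b$, let $\Delta(a,b)$ be the number closest to $|b|/(1+\tau)$ in the interval
$\big[\,|a-b|/(1+2\tau),\ |a-b|\,\big]$. Put $\Psi(q,x)=\sum_i\Delta(q_i,x_i)^p$. Then
\begin{equation}\label{eq:sandwich}
\Psi(q,x)\le\|q-x\|^p\le(1+2\tau)^p\,\Psi(q,x).
\end{equation}
Define $\Gamma(s)=\Delta(1,s)^p-(|s|/(1+\tau))^p$. We have $\Delta(0,b)=|b|/(1+\tau)$, and $\Delta(a,b)=|a|\,\Delta(1,b/a)$ for $a\ne0$. Hence
\begin{equation}\label{eq:split}
\Psi(q,x)=\frac{\|x\|^p}{(1+\tau)^p}+\sum_{i:\,q_i\ne0}|q_i|^p\,\Gamma(x_i/q_i).
\end{equation}

\begin{lemma}\label{lem:gamma}
The function $\Gamma$ vanishes for $|s|\ge2/\tau$, is $2p\tau^{1-p}$-Lipschitz, and satisfies
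\[ |\Gamma(s)|\le p\tau^{1-p},\qquad \Gamma(s)^2\le4p^2\tau^{2-p}\big(1+\Delta(1,s)^p\big). \]
\end{lemma}

\begin{proof}
Write $y=|s|/(1+\tau)$ and $h=\Delta(1,s)$. If $|s|\ge1+1/\tau$, then $1\le\tau y$. So $y\le|1-s|\le(1+2\tau)y$, which gives $h=y$ and $\Gamma(s)=0$.

Now let $|s|\le1+1/\tau$. Then both $y$ and $|1-s|/(1+2\tau)$ are at most $1/\tau$, and so $h\le1/\tau$.
The interval that defines $h$ contains $|1-s|/(1+\tau)$, so $|h-y|\le1$. Therefore
\[ |\Gamma(s)|\le p\max(h,y)^{p-1}\le p\tau^{1-p}. \]
Both $h$ and $y$ are $1$-Lipschitz in $s$, since $h$ is the median of three $1$-Lipschitz functions. This gives the Lipschitz bound.

For the last claim, put $\bar h=\max(1,h)$, which lies in $[1,1/\tau]$. It suffices to show that $\max(h,y)^{2p-2}\le4\tau^{2-p}\bar h^p$.
If $h\ge y$, this follows from $h\le1/\tau$. If $h<y$, then $h=|1-s|$ and so $y\le(1+\bar h)/(1+\tau)\le2\bar h$.
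The function $(1+v)^2/v$ increases for $v\ge1$, so $(1+\bar h)^2/\bar h\le(1+\tau)^2/\tau$, and hence $y^2\le\bar h/\tau$. Thus
$y^{2p-2}=(y^2)^{p-2}y^2\le4\tau^{2-p}\bar h^p$.
\end{proof}

\subsection{Nearest neighbor search via the sketch}

We first solve the near neighbor problem for queries of bounded norm.

\begin{lemma}\label{lem:sketch}
Let $r\ge1$ and $K=r^p$. For queries with $\|q\|\le r$, the $(1+2\tau)(1+\tau/2)^{1/p}$-approximate near neighbor problem can be solved with
probability $\frac56$ by one lookup in a table with
\[ n^{(pK)^{O(1)}\tau^{-p}\ln(2/\tau)} \]
entries. The address is computed from $q$ and stored random variables in time $O(dN)$, where $N=O(K^2p^2\tau^{-p}\log n)$.
\end{lemma}

\begin{proof}
Discard the points of norm greater than $2r$, since they are not near any query. Put
\[ M=Kp\tau^{1-p},\qquad \xi=\frac{\tau^2}{300MK},\qquad B=\big\lceil(2r/\xi^2)^p/\xi\big\rceil . \]

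{\em One symbol of the sketch.}
Add to $q$ a dummy coordinate $q_0=(K-\|q\|^p)^{1/p}$. Draw independent Fr\'echet variables $Z_0,\dots,Z_d$ and a uniformly random function
$g:\{1,\dots,d\}\to\{1,\dots,B\}$. Let $I$ be the index that maximizes $|q_i|Z_i$, and let $A=q_IZ_I$.
By Fact \ref{fact:frechet}, $\Pr[I=i]=|q_i|^p/K$, and $|A|/r$ is a Fr\'echet variable.
If $I=0$ or $|A|\notin[\xi,1/\xi]$, the symbol is $\bot$. Otherwise it is $(g(I),\tilde A)$, where $\tilde A$ is a multiple of $\xi^2$ nearest to $A$.
There are $O(B\xi^{-3})$ possible symbols.

Fix a database point $x$. Let $Y=K\,\Gamma(x_I/q_I)$ if $I\ne0$, and $Y=0$ otherwise. Then $\E Y$ is the sum in \eqref{eq:split}.
Write $\Psi=\Psi(q,x)$ and $\Psi_+=\max(1,\Psi)$. By Lemma \ref{lem:gamma},
\[ |Y|\le M,\qquad \E Y^2\le4Kp^2\tau^{2-p}(K+\Psi)\le8K^2p^2\tau^{2-p}\Psi_+ . \]

{\em Decoding a symbol.}
We approximate $Y$ by a quantity $\tilde Y$ that depends on $q$ only through the symbol. If the symbol is $\bot$, let $\tilde Y=0$. Otherwise, let
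$\tilde b$ be the number of largest absolute value among the $x_iZ_i$ with $g(i)=g(I)$, and let $\tilde Y=K\,\Gamma(\tilde b/\tilde A)$.
Clearly $|\tilde Y|\le M$, and $\tilde Y=Y$ when $I=0$.

Call the draw {\em bad} if $|A|\notin[\xi,1/\xi]$, or if $I\neq0$ and some $i\ne I$ has $g(i)=g(I)$ and $|x_i|Z_i>\xi^2$.
Since $g$ is independent of the $Z_i$, this has probability at most
\[ \exp(-(r/\xi)^p)+K\xi^p+\frac{\|x\|^p}{B\xi^{2p}}\le3K\xi . \]
Suppose the draw is not bad and $I\ne0$. Then $|\tilde b-x_IZ_I|\le2\xi^2$, $|\tilde A-A|\le\xi^2/2$ and $|\tilde A|\ge\xi/2$.
So $s=x_I/q_I$ and $\tilde s=\tilde b/\tilde A$ satisfy $|\tilde s-s|\le2\xi(2+|s|)$.
If $|s|>4/\tau$, then $|\tilde s|\ge|s|/2>2/\tau$ and $Y=\tilde Y=0$. Otherwise $|\tilde s-s|\le12\xi/\tau$, and the Lipschitz bound gives
$|\tilde Y-Y|\le24M\xi/\tau$. Altogether,
\[ \E|\tilde Y-Y|\le6MK\xi+24M\xi/\tau\le\tau/10 . \]
It follows that $\E\tilde Y^2\le\E Y^2+M\tau/5\le9K^2p^2\tau^{2-p}\Psi_+$.

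{\em The table.}
The sketch consists of $N$ independent symbols. Let $\hat\Psi(x)$ be $\|x\|^p/(1+\tau)^p$ plus the average of the $N$ values of $\tilde Y$.
Apply Bernstein's inequality with deviation $\tau\Psi_+/10$, and take a union bound over $V$. For a suitable $N=O(K^2p^2\tau^{-p}\log n)$, with probability
at least $\frac56$ every $x$ satisfies
\[ |\hat\Psi(x)-\Psi(q,x)|\le\tfrac\tau5\max\{1,\Psi(q,x)\}. \]
For each possible sketch, the table stores a point $z$ that minimizes $\hat\Psi$. If $\|q-x^*\|\le1$, then $\hat\Psi(z)\le\hat\Psi(x^*)\le1+\tau/5$.
Hence $\Psi(q,z)\le\frac{1+\tau/5}{1-\tau/5}\le1+\tau/2$, and \eqref{eq:sandwich} gives the approximation factor.
Finally $\ln(B\xi^{-3})=O(p^2\ln(2/\tau)+p\ln K)$, which gives the number of entries.
\end{proof}

The tree of Section \ref{sec:tree} removes the assumption on the norm of the query.

\begin{theorem}\label{thm:small}
For every $p>2$, $1<c\le3$ and $V\subset\ell_p^d$, there is a data structure of size $O(d^2n^\rho)$ that returns a $c$-ANN in time
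$O(\rho\,d^2\log^3n)$ with probability $1-n^{-2}$, where
\[ \rho=p^{O(1)}\Big(\frac2{c-1}\Big)^p\log\frac8{c-1}. \]
The implied constants are absolute.
\end{theorem}

\begin{proof}
Build the tree of Lemma \ref{lem:tree} in setting (I), with $j=1$, $\gamma=1/p$, $\delta=1$ and exponent $8L$. By \eqref{eq:L}, $L=O(p\log p)$.
So the tree has $d\,n^{O(p\log p)}$ nodes, and $K=r^p=(1+1/p)^p\Lambda=O(p\log p)$.

Let $\tau=\frac{c-1}2(1-\frac1p)$. Then $\tau\ge\frac{c-1}4$ and $\tau^{-p}\le4(\frac2{c-1})^p$. At each node with center $m$, store the table of
Lemma \ref{lem:sketch} for the set $V-m$, using random variables independent of the tree. A query searches the tree, and then looks up $q-m$ in the table of
the node where it stopped. With probability at least $(5/6)^2>2/3$ this solves the near neighbor problem with approximation
\[ c'=(1+2\tau)(1+\tau/2)^{1/p}\le1+2\tau+\frac{3\tau}{2p}. \]
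Since $c\ge1+2\tau+2\tau/p$ and $c'\le3$, we have $(1+\zeta)c'\le c$ for $\zeta=\tau/(6p)$. Lemma \ref{lem:him} completes the proof.
\end{proof}

\section{Lower bounds for decision trees}\label{sec:lower}

In this section we show that the exponents above are essentially optimal for decision trees. We reduce the lower bound to a statement about one
coordinate, and then construct suitable distributions on the line.

\paragraph{The model.}
A {\em randomized decision tree} draws a random string, and assigns to each database a rooted tree with labeled nodes and arbitrary degrees.
A search starts at the root. At each node it either chooses a child by its index, or stops and accepts or rejects. This choice is an arbitrary function of the query,
the random string and the labels read so far. The search must accept with probability $\frac23$ if some point is within distance $1$ of the query, and must reject with
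probability $\frac23$ if no point is within distance $c$. The {\em size} is the maximum number of nodes. The {\em record} of a search consists of the labels
read and the choices made. We only consider trees whose records can be encoded in $\sqrt n$ bits.

The near neighbor structures of Sections \ref{sec:tree} and \ref{sec:sketch} are of this kind. Given the random string, each label is determined by $O(d)$ coordinates
of database points, and a table is a node with many children. On the inputs constructed below, with $d=O(\log n)$, their records have $\log^{O(1)}n$ bits.
A cell-probe structure that makes $T$ probes to $S$ cells also unfolds into a decision tree, of size $O(S^T)$.

\subsection{Reduction to one coordinate}

Let $(Q,X)$ be a pair of real random variables with finite supports and marginal laws $\nu$ and $\mu$.
For a distribution $\nu'$ on the support of $\nu$, let $\mu'$ be the law of $X$ when $Q$ is drawn from $\nu'$ and the conditional law of $X$ given $Q$ is unchanged.
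Write $\KL$ for relative entropy. We say that the pair is
\begin{itemize}
\item {\em $\lambda$-contracting} if $\KL(\mu'\|\mu)\le\lambda\KL(\nu'\|\nu)$ for every $\nu'$;
\item {\em $c$-separated} if $\E|Q-X'|^p>c^p\,\E|Q-X|^p$, where $X'\sim\mu$ is independent of $Q$.
\end{itemize}
The contraction inequality passes to $d$ independent copies of the pair \cite{AG76}. Indeed, let $(Q_1,\dots,Q_d)\sim\nu'$, and let each $X_i$ be generated from $Q_i$
independently. Then $X_i$ and $X_{<i}$ are independent given $Q_{<i}$. The chain rule and convexity give
\begin{equation}\label{eq:tensor}
\KL(\mu'\|\mu^d)\le\sum_i\E\KL(\mu'_{X_i|Q_{<i}}\|\mu)\le\lambda\sum_i\E\KL(\nu'_{Q_i|Q_{<i}}\|\nu)=\lambda\KL(\nu'\|\nu^d).
\end{equation}

\begin{lemma}\label{lem:rect}
Suppose there is a $c$-separated, $\lambda$-contracting pair with $0<\lambda\le1$. Then there is a constant $C$ such that for all large $n$ and all $d\ge C\ln n$,
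every randomized decision tree for the $c$-approximate near neighbor problem in $\ell_p^d$ has size greater than $n^{1/(400\lambda)}$.
\end{lemma}

\begin{proof}
We define two distributions on inputs. Under $P_0$, the query $q\sim\nu^d$ and the points $x^1,\dots,x^n\sim\mu^d$ are independent.
Under $P_1$, we pick a uniform index $k$, draw the coordinate pairs of $(q,x^k)$ as independent copies of $(Q,X)$, and draw the other points independently from $\mu^d$.
Choose $a$ with $\E|Q-X|^p<a<c^{-p}\E|Q-X'|^p$, and scale all vectors by $(ad)^{-1/p}$. By Hoeffding's bound, for large $C$ the following hold with
probability at least $0.99$: under $P_1$ some point is within distance $1$ of $q$, and under $P_0$ no point is within distance $c$.
So a correct tree rejects with probability at least $0.66$ under $P_0$, and at most $0.35$ under $P_1$.

Suppose its size is $S\le n^{1/(400\lambda)}$, and fix the random string. The inputs that produce a given record form a rectangle $A\times B$, where $A$ is a set of
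queries and $B$ is a set of databases. Call the rectangle {\em large} if
\[ \nu^d(A)\ge\frac1{200S}\qquad\text{and}\qquad\mu^{dn}(B)\ge\frac{2^{-\sqrt n}}{100}. \]
Each database admits at most $2S$ records, and there are at most $2^{\sqrt n}$ records in all. So the rectangles that are not large have total $P_0$-measure at most $0.02$.

Let $A\times B$ be large. Let $g(x)=\Pr[q\in A\mid x]/\nu^d(A)$, where $(q,x)$ is a correlated pair. This is the density, with respect to $\mu^d$, of the law of $x$ given $q\in A$. Then
\begin{equation}\label{eq:planted}
P_1(A\times B)=P_0(A\times B)\cdot\E\Big[\frac1n\sum_kg(x^k)\ \Big|\ (x^1,\dots,x^n)\in B\Big].
\end{equation}
By \eqref{eq:tensor}, $\E[g\ln g]\le\lambda\ln(200S)$ under $\mu^d$. Since $g\ln g\ge-1$ pointwise, for large $n$ we get
\[ \E\big[g\cdot\mathbf{1}\{g>n^{1/3}\}\big]\le\frac{3(\lambda\ln(200S)+1)}{\ln n}\le0.01 . \]
So $\min(g,n^{1/3})$ has mean at least $0.99$. By the Chernoff bound, $\frac1n\sum_kg(x^k)\ge0.98$ except on a set of databases of measure $\exp(-\Omega(n^{2/3}))$.
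For large $n$ this is at most one percent of the measure of $B$. Then \eqref{eq:planted} gives $P_1(A\times B)\ge0.97\,P_0(A\times B)$.

Sum over the large rejecting rectangles and average over the random string. The tree rejects under $P_1$ with probability at least
$0.97\,(0.66-0.02)>0.35$, a contradiction.
\end{proof}

\subsection{Hard distributions}

Our first pair is useful when $c<3$.

\begin{lemma}\label{lem:pair1}
If $9p^2(\frac{c-1}2)^p\le1$, then there is a $c$-separated, $\lambda$-contracting pair with $\lambda\le9p^2(\frac{c-1}2)^p$.
\end{lemma}

\begin{proof}
Let $\tau=\frac{c-1}2\cdot\frac{p+1}{p-1}$ and $\lambda=p^2\tau^p$. The bound on $\lambda$ holds because $(\frac{p+1}{p-1})^p\le9$.
Let $Q=\tau$ with probability $1/p$, and $Q=-\tau$ otherwise. If $Q=\tau$, let $X=1+\tau$ with probability $\lambda$. In all other cases let $X=0$.
The channel from $Q$ to $X$ is a mixture of a deterministic map, with weight $\lambda$, and a constant map. So the pair is $\lambda$-contracting, by joint
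convexity of $\KL$ and the data processing inequality.

Let $\eta=\Pr[X\ne0]=p\tau^p$. Then $\E|Q-X|^p=(1-\eta)\tau^p+\eta<\eta(1+1/p)$, and
\[ \E|Q-X'|^p-\E|Q-X|^p=\eta\,(1-1/p)\big((1+2\tau)^p-1\big). \]
By convexity of the $p$-th power,
\[ \frac{\E|Q-X'|^p}{\E|Q-X|^p}>1+\frac{p-1}{p+1}\big((1+2\tau)^p-1\big)\ge\Big(1+2\tau\,\frac{p-1}{p+1}\Big)^p=c^p. \qedhere \]
\end{proof}

The second pair has doubly exponential tails. It takes one of two forms, according to the parity of a parameter $k$. The two forms match settings (I) and (II).

\begin{lemma}\label{lem:pair2}
Let $k\ge2$ be an integer and let $u\ge4$. Put $j=\lfloor k/2\rfloor$, and let $\omega=1$ if $k$ is even and $\omega=\ln u$ if $k$ is odd. If
\begin{equation}\label{eq:cond}
3\omega(3u)^j\le p\ln\frac{2k+1}c,
\end{equation}
then there is a $c$-separated, $(35/u)$-contracting pair.
\end{lemma}

\begin{proof}
The variable $Q$ ranges over the integers of $[-k,k]$ that have the parity of $k$. For $|a|\ge2$ put
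\[ \nu(a)=\exp\big(-\omega(3u)^{\lfloor|a|/2\rfloor}\big). \]
These values have total mass $\veps_0\le e^{-2u}$. The remaining mass is placed on $0$ if $k$ is even, and is split equally between $\pm1$ if $k$ is odd.
Given $Q=a\ne0$, we obtain $X$ by a unit step from $a$: outward (away from the origin) with probability $1/u$, and inward otherwise.
Given $Q=0$, we let $X=\pm1$ uniformly.

{\em Separation.} We always have $|Q-X|=1$. The event that $Q=k$ and $X'=-k-1$ has probability $\nu(k)^2/u>\exp(-3\omega(3u)^j)$.
By \eqref{eq:cond} this exceeds $(c/(2k+1))^p$, so the pair is $c$-separated.

{\em Contraction.} We use the function $\psi(y)=y\ln(1+y)$ for $y\ge0$. It is increasing and convex, with $\psi(2y)\le4\psi(y)$, and so
$\psi(y+y')\le2\psi(y)+2\psi(y')$. For $0\le w\le1$ and $0\le y\le y^*$,
\begin{equation}\label{eq:psi}
\psi(wy)\le w\,\psi(y)\,\frac{\ln(1+wy^*)}{\ln(1+y^*)}\le w\,\psi(y).
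\end{equation}
This holds because $\ln(1+wy)$ is a convex function of $\ln(1+y)$ that vanishes at $0$. We also have the elementary bounds
\begin{equation}\label{eq:phi}
\tfrac12\,\psi(|y-1|)\le y\ln y-y+1\le\tfrac1{\ln2}\,\psi(|y-1|)\qquad(y\ge0).
\end{equation}
For $y\ge1$ they follow from $2\frac{y-1}{y+1}\le\ln y\le y-1$. For $y\le1$, the middle term lies between $(1-y)^2/2$ and $(1-y)^2$, and $\psi(1-y)$ lies between
$(1-y)^2\ln2$ and $(1-y)^2$.

Fix $\nu'$, and let $f=\nu'/\nu$ and $g=\mu'/\mu$. Put
\[ y_a=|f(a)-1|,\qquad T_a=\nu(a)\psi(y_a),\qquad T=\sum_aT_a,\qquad U_z=\mu(z)\psi(|g(z)-1|). \]
By \eqref{eq:phi}, $T\le2\KL(\nu'\|\nu)$ and $\KL(\mu'\|\mu)\le\sum_zU_z/\ln2$. Since $24/\ln2<35$, it suffices to show that $\sum_zU_z\le12T/u$.

Let $w_{az}=\Pr[Q=a\mid X=z]$. Then $g(z)-1=\sum_{a=z\pm1}w_{az}(f(a)-1)$, and so
\[ U_z\le2\sum_{a=z\pm1}\mu(z)\,\psi(w_{az}y_a). \]
For $z\ne0$, we bound the term $\mu(z)\psi(w_{az}y_a)$ according to the type of the step from $a$ to $z$.
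\begin{itemize}
\item The step is outward. Then $\mu(z)w_{az}=\nu(a)/u$, and by \eqref{eq:psi} the term is at most $T_a/u$.
\item The step is inward, so that $|a|\ge2$. Here $\mu(z)w_{az}\le\nu(a)$. Applying \eqref{eq:psi} with $y^*=1/\nu(a)$ bounds the term by
\[ T_a\cdot\frac{\ln(1+1/\mu(z))}{\ln(1/\nu(a))}. \]
Let $l=\lfloor|a|/2\rfloor$. The mass $\mu(z)$ is at least $\frac14$ if $|a|=2$, at least $\frac1{4u}$ if $|a|=3$, and at least
$\frac1u\exp(-\omega(3u)^{l-1})$ if $|a|\ge4$. In each case $\ln(1+1/\mu(z))\le3\omega(3u)^{l-1}=\frac1u\ln(1/\nu(a))$. So the term is at most $T_a/u$.
\item The step is from $a=0$, so that $k$ is even. By \eqref{eq:psi}, the two such terms sum to at most $T_0$. We claim that $T_0\le T/u$.
Let $w=\veps_0/\nu(0)$ and $y=y_0/w$. Since $\sum_a\nu(a)(f(a)-1)=0$, we have $y\le\sum_{a\ne0}\nu(a)y_a/\veps_0$, and so $\veps_0\psi(y)\le T$ by convexity.
Since $f(0)\le2$, we have $y\le1/w$. Now \eqref{eq:psi} with $y^*=1/w$ gives $T_0\le\veps_0\psi(y)\ln2/\ln(1/\veps_0)\le T/u$.
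\end{itemize}
Summing these bounds gives $\sum_{z\ne0}U_z\le6T/u$.

It remains to treat $z=0$, which occurs only for odd $k$. Then $\mu(0)\ge\frac12$. Since $\sum_z\mu(z)(g(z)-1)=0$, we have
$|g(0)-1|\le\sum_{z\ne0}\frac{\mu(z)}{\mu(0)}|g(z)-1|$, and these coefficients sum to at most $1$. Convexity and $\psi(0)=0$ give $U_0\le\sum_{z\ne0}U_z$.
Hence $\sum_zU_z\le12T/u$.
\end{proof}

Combining the three lemmas gives our lower bounds.

\begin{theorem}\label{thm:lower}
Fix $p>2$ and $c>1$, let $n$ be large, and let $d\ge C(p,c)\log n$. Suppose that a randomized decision tree of size at most $n^\rho$, $\rho\ge1$, solves the
$c$-approximate near neighbor problem in $\ell_p^d$. Then
\begin{itemize}
\item $\rho=\Omega\big(p^{-2}(\frac2{c-1})^p\big)$;
\item $\rho=\Omega(p^{1/\lceil c\rceil})$, so that a constant $\rho$ forces $c=\Omega(\log p)$;
\item $\rho=\Omega(p^{1/j})$, where $j\ge1$ is the least integer with $c<4j+1$;
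\item $\rho=\Omega((p/\log p)^{1/j})$, where $j\ge1$ is the least integer with $c<4j+3$.
\end{itemize}
The implied constants are absolute in the first two bounds, and depend only on $c$ in the last two.
\end{theorem}

\begin{proof}
The first bound follows from Lemmas \ref{lem:rect} and \ref{lem:pair1}. It is trivial when the hypothesis of Lemma \ref{lem:pair1} fails, since $\rho\ge1$.
For the other bounds, Lemmas \ref{lem:rect} and \ref{lem:pair2} give $\rho=\Omega(u)$ whenever \eqref{eq:cond} holds, and this too is trivial when $u<35$.
For the second bound take $k=2\lceil c\rceil$ and $u=p^{1/\lceil c\rceil}/9$, noting that $\ln\frac{2k+1}c\ge1$.
For the third take $k=2j$ and $u=a\,p^{1/j}$. For the fourth take $k=2j+1$ and $u=a\,(p/\ln p)^{1/j}$.
In these two cases \eqref{eq:cond} holds for a small enough constant $a>0$ that depends on $c$.
\end{proof}

\paragraph{Comment.}
Three gaps remain. For $c\le3$, the upper and lower bounds on the exponent differ by a factor $p^{O(1)}\log\frac8{c-1}$.
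At an odd integer $c\ge5$, we only know that the exponent lies between its values on the two adjacent intervals.
Finally, for a cell-probe structure with $T$ probes, Theorem \ref{thm:lower} bounds the exponent only after division by $T$.
So it does not exclude a better tradeoff for structures that make many probes and are not trees. The same question is open for $\ell_\infty$.

\end{document}
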